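\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\begin{document}

\title{Lattices in $\SO(n,1)$, $n\geq 5$, Have Ergodic Dimension $\lceil n/2\rceil$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ergodic dimension of a group, defined by Gaboriau, is the least dimension of an invariant random contractible complex on the group. We prove that it equals $\lceil n/2\rceil$ for every lattice in $\SO(n,1)$, $n\geq 5$. The proof builds a higher-dimensional analogue of the sparse connected graphs used in the theory of cost: suitable finite covers of an arithmetic hyperbolic manifold have all of their homology below the middle dimension, with arbitrary local coefficients, carried by an arbitrarily small fraction of the volume. Poincar\'e duality then removes the cells above the middle dimension. The sparse sets come from iterated algebraic fibrations, and a Lefschetz theorem for totally geodesic hypersurfaces keeps the iteration going. The recently proved $\F_p$-Singer conjecture for these manifolds is used as an input.
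\end{abstract}

\section{Introduction}

\subsection{Cost and Ergodic Dimension}

The \textbf{cost} of a countable group measures how few edges an invariant random connected graph on the group can have~\cite{Ga00}. Khezeli~\cite{Kh} proved that every free probability-measure-preserving (pmp) action of a product of two infinite groups has cost one, and Slutsky~\cite{Sl} found a criterion that also covers higher rank lattices. In general, the cost depends on the action~\cite{OA}, so one is led to ask what the best action can achieve.

Graphs are the one-dimensional part of a theory developed by Gaboriau in~\cite{Ga02}, where connected graphs are replaced by contractible complexes. The \textbf{ergodic dimension} of a group is the least dimension of an invariant random contractible simplicial complex on it. It is a measure equivalence invariant. Among infinite groups, it equals one exactly for the treeable ones.

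Lower bounds on the ergodic dimension come from the $\ell^2$-Betti numbers $\beta_k$. Upper bounds usually come from the classifying space of a measure equivalent group. For lattices in $\SO(n,1)$, these two sources leave the whole range between $n/2$ and $n-1$ open; see~\cite{Ga02,CGMT}. We show that the lower end is the right one.

\begin{theorem}\label{thm:main}
For $n\geq 5$, every lattice in $\SO(n,1)$ has ergodic dimension $\lceil n/2\rceil$.
\end{theorem}

\begin{corollary}\label{cor:discrete}
For $n\geq 5$, every discrete subgroup $H$ of $\SO(n,1)$ has ergodic dimension at most $\lceil n/2\rceil$, and $\beta_k(H)=0$ for all $k>n/2$.
\end{corollary}

The same formula is known for $n=2,3$. Our proof does not cover $n=4$, because its last step needs $\lceil n/2\rceil\geq 3$. The upper bound is attained by a profinite action of one particular lattice, and we make no claim about all free actions. The proof relies on the recent preprint~\cite{Si}; the statement we use is Theorem~\ref{thm:singer} below.

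\subsection{Ideas, Sketch of the Proof, and Further Results}

\subsubsection{Sparse sets that carry homology}

A standard way to obtain cost one is to find a connected invariant subgraph of small density and apply the induction formula. Our substitute in higher degrees is the following.

\begin{theorem}\label{thm:sparse}
Let $M$ be a triangulated closed arithmetic hyperbolic $n$-manifold of simplest type and let $\epsilon>0$. There are a finite cover $M'\to M$ and a subcomplex $Y\subseteq M'$ with at most $\epsilon\deg(M'\to M)$ simplices such that $H_j(Y;V)\to H_j(M';V)$ is onto for every $j<n/2$ and every local system $V$.
\end{theorem}

For even $n$ this fails in degree $n/2$, since $\beta_{n/2}>0$. We prove it by homotoping the identity of the chain complex to a map with sparse image. By Poincar\'e duality, the transposed homotopy splits the boundary operator above the middle dimension, except on a sparse set of simplices. If these splittings converge, then the high-dimensional cells can be discarded.

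\subsubsection{Iterated fibrations and a Lefschetz theorem}

Suppose that a group maps onto $\Z$ with kernel of type $\FP_j$. Then $j$-chains can be pushed to every $L$-th fiber, except for long cylinders over the $(j-1)$-cells of the fiber. The fibers have density of order $1/L$. The cylinders are sparse if the \emph{kernel} has the desired property in degree $j-1$. So one has to fiber the kernel again, and to repeat this $j$ times.

Each repetition needs the $\ell^2$-Betti numbers of the current kernel to vanish in a range. Such kernels are not convex cocompact, and the Singer conjecture says nothing about them directly. We show that the common kernel of $i$ classes has vanishing $\ell^2$-homology in degree $l$ whenever $2l+i<n$, provided that the classes are linear combinations of classes dual to totally geodesic hypersurfaces (Proposition~\ref{prop:lefschetz}). We then show that the fibrations can be chosen among these combinations (Proposition~\ref{prop:fiber}).

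\subsubsection{Integer coefficients and the parity of $n$}

The above is done over each prime field, and a B\'ezout-type identity combines the results over $\Z$. For odd $n$ there is one degree to spare, and this makes the splittings converge. For even $n$ there is none. Instead, we use that the first kernel is still $\ell^2$-acyclic in degree $n/2-1$. With a $p$-adic argument, this yields a fibration over $\Z$ and confines the later corrections to its sparse fibers.

\subsection{Related Works}

\begin{itemize}
\item Conley, Gaboriau, Marks and Tucker-Drob~\cite{CGMT} remove the top-dimensional cells of an aspherical manifold by using a one-ended spanning forest in the dual graph. Our use of duality extends this idea from one dimension to half of the dimensions.
\item Virtual fibering from $\ell^2$-acyclicity is due to Kielak~\cite{Ki}, building on Agol~\cite{Ag}. It was extended to higher finiteness properties and arbitrary fields by Fisher~\cite{Fi}; see also~\cite{OS}. Lemma~\ref{lem:tame} adapts Kielak's argument. We give the proof because we need to control which characters occur.
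\item Chen~\cite{Ch} studies the $\ell^2$-Betti numbers twisted by one character of a congruence hyperbolic manifold, by reducing to totally geodesic hypersurfaces. Proposition~\ref{prop:lefschetz} uses the same reduction for several characters and all fields. Lemma~\ref{lem:span} is a form of the dimension theory in~\cite{BG}.
\item Small representatives of homology classes appear in the work of Fr\k{a}czyk~\cite{Fr} on degree one in higher rank. Collapsing long cyclic covers is central in~\cite{ABFG}. There, the number of cells is made small; here, the volume that they occupy must be small too.
\end{itemize}

\subsection{The Structure of the Paper}

Section~\ref{sec:def} collects the definitions and the quoted results. Section~\ref{sec:lefschetz} proves the Lefschetz theorem, and Section~\ref{sec:fiber} the fibering results. Section~\ref{sec:sparse} constructs the sparse homotopies and proves Theorem~\ref{thm:sparse}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

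\section{Definitions and Notation}\label{sec:def}

\subsection{Invariant Random Complexes}

Given a free pmp action $\Gamma\curvearrowright\Omega$, an \textbf{invariant complex} is a measurable equivariant assignment $\omega\mapsto\bs Y_\omega$ of simplicial complexes with vertices in $\Gamma\times\N$. It need not be locally finite. The ergodic dimension of $\Gamma$ is the least dimension of an almost surely contractible invariant complex, over all free actions.

We use two facts from~\cite[Sections 3 and 6]{Ga02}. First, all lattices in one Lie group have the same ergodic dimension. Second, $\beta_k(\Gamma)$ can be computed from any contractible invariant complex $\bs Y$, using any exhaustion by invariant subcomplexes that have bounded degrees and finite vertex intensity. In particular, if $\dim\bs Y\leq d$, then $\beta_k(\Gamma)=0$ for $k>d$. Moreover, $\beta_d(\Gamma)=0$ if and only if almost surely no member of the exhaustion carries a nonzero $\ell^2$-cycle of dimension $d$.

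\begin{lemma}\label{lem:subgroup}
Let $\Gamma$ be a lattice in a Lie group $G$, with ergodic dimension at most $d$. Then every discrete subgroup $H\leq G$ has ergodic dimension at most $d$. If $\beta_d(\Gamma)=0$, then $\beta_d(H)=0$.
\end{lemma}
\begin{proof}
Let $\bs Y$ be a contractible invariant complex for $\Gamma\curvearrowright\Omega$, of dimension at most $d$, with an exhaustion $\bs Y^i$ as above. Let $H$ act on the probability space $G\times_\Gamma\Omega$, multiplied by any free action of $H$. To $[g,\omega]$ assign $g\bs Y_\omega$, whose vertices lie in $g\Gamma\times\N$. A Borel fundamental domain for $H$ in $G$ allows us to index these vertices equivariantly by elements of $H\times\N$. This proves the first claim.

Let compact sets $B_i$ exhaust $G$. The subcomplexes of $g\bs Y^i_\omega$ spanned by the vertices in $HB_i\times\{1,\dots,i\}$ form an exhaustion for $H$. If $\beta_d(\Gamma)=0$, they carry no nonzero $\ell^2$-cycles of dimension $d$.
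\end{proof}

\subsection{Chain Complexes and Heights}

Let $R$ be a field or a subring of $\Q$, and let $H$ be a group. A \textbf{complex} is a chain complex of free $RH$-modules in nonnegative degrees, with chosen bases. The $H$-translates of the basis elements are its \textbf{cells}. A complex is \textbf{finite} if it has finitely many orbits of cells. A \textbf{resolution} is a free resolution of the trivial module $R$. The group $H$ has type $\FP_j(R)$ if some resolution is finitely generated in degrees $\leq j$. A \textbf{$j$-truncation} is a finite subcomplex of such a resolution, spanned by all cells of degree $\leq j$ and some orbits of $(j+1)$-cells.

For a map $h$ of degree one, write $[\partial,h]:=\partial h+h\partial$. Maps that are given only in degrees $\leq j$ are extended by zero. We will use the following identity twice. Let $f$ be a chain map and let $0\neq a\in R$. If $f=s+ag$ in degrees $\leq j$ and $a=e+[\partial,h]$, then $a(\partial g-g\partial)=s\partial-\partial s$ in these degrees, and hence
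\begin{equation}\label{eq:bezout}
f-[\partial,hg]=s+eg+h\,\frac{s\partial-\partial s}{a}\qquad\text{in degrees}\leq j.
\end{equation}

Let $\psi:H\to\R$ be a homomorphism. A \textbf{height} is a real function on the cells such that translation by $g\in H$ adds $\psi(g)$. A complex that is finitely generated in degrees $\leq j$ is \textbf{$(\psi,j)$-contractible} if, for some equivariant $h$, the map $1-[\partial,h]$ strictly raises the height in degrees $\leq j$. Taking powers of this map makes the gain as large as we like, so the choice of the height does not matter. The condition consists of finitely many strict inequalities, so it is open in $\psi$. If $H_0$ of the complex is nonzero, it forces $\psi\neq0$. We use the criterion of Bieri and Renz~\cite{BR}; see~\cite[Section 5]{Fi} for general coefficients:
\begin{equation}\label{eq:BR}
\parbox{0.84\linewidth}{\emph{If $\psi:H\to\Z$ and a resolution is both $(\psi,j)$- and $(-\psi,j)$-contractible, then $\ker\psi$ has type $\FP_j(R)$.}}
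\end{equation}

\subsection{$\ell^2$-Betti Numbers over a Field}

Let $A$ be a finitely generated right-angled Artin group and let $F$ be a field. Fix a bi-invariant order on $A$. The series with well-ordered support form a division ring $F((A))$. For $H\leq A$, let $D(H)$ be the division subring generated by $FH$. Its elements are supported in $H$. The following facts are standard.
\begin{enumerate}[label=(D\arabic*)]
\item Representatives of distinct cosets $Hg$ are left linearly independent over $D(H)$. So, for $N\trianglelefteq H$, the ring $D(N)H$ is a crossed product of $D(N)$ by $H/N$, and $H_*(H;D(N)H)=H_*(N;D(N))$.
\item If $H/N$ is finitely generated and virtually abelian, then $D(N)H$ is a Noetherian domain, and $D(H)$ is its Ore division ring of fractions. If $H/N$ is finite, then $D(N)H=D(H)$.
\end{enumerate}
Put $b_l(H;F):=\dim_{D(H)}H_l(H;D(H))$. Its vanishing is unaffected by passing to a subgroup of finite index. By (D1), $D(H)$ is the Hughes-free division ring of $FH$, which is unique~\cite{Hu}. Hence $b_l(H;F)$ is the $\ell^2$-Betti number over $F$ used in~\cite{AOS,Fi,Si}, and $b_l(H;\Q)=\beta_l(H)$.

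\subsection{Arithmetic Manifolds and Walls}\label{subsec:walls}

Take an anisotropic quadratic form over a totally real number field, of signature $(n,1)$ at one real place and definite at the others. An example is $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. The associated arithmetic lattices are the cocompact lattices \textbf{of simplest type}. A totally geodesic subspace of $\HH^n$ is \textbf{rational} if it is defined over the number field.

By~\cite{BHW,HW12}, such a lattice has a torsion-free orientation-preserving subgroup $\Gamma$ of finite index with the following property. There are finitely many $\Gamma$-orbits of rational hyperplanes such that $\Gamma$ acts freely and cocompactly on their dual cube complex, with special quotient. This quotient has a local isometry to the Salvetti complex of a right-angled Artin group $A$, which embeds $\Gamma$ in $A$~\cite{HW08}. \emph{We fix $\Gamma\leq A$ from now on.}

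A \textbf{rational manifold} is a quotient $S=\Lambda\backslash P$, where $P$ is a rational subspace of positive dimension and $\Lambda$ has finite index in the stabilizer of $P$ in $\Gamma$. It is either a circle or a closed arithmetic hyperbolic manifold of simplest type.

\begin{theorem}[Singer property; \cite{Do} for $\Q$, \cite{Si} for $\F_p$]\label{thm:singer}
Let $F$ be a prime field. The $\ell^2$-Betti numbers over $F$ of a closed arithmetic hyperbolic manifold of simplest type vanish outside the middle dimension. In particular, $b_l(\pi_1S;F)=0$ for every rational manifold $S$ and every $l<\frac12\dim S$.
\end{theorem}

Let $\dim S\geq2$. A \textbf{wall} in $S$ is a closed, connected, embedded, co-oriented, totally geodesic hypersurface whose lifts are rational. It is itself a rational manifold. Intersection with a wall is a homomorphism $\pi_1S\to\Z$, called a \textbf{wall class}. Let $W(S)$ be the $\Q$-span of the wall classes. For $\Gamma'$ of finite index in $\Gamma$, write $W(\Gamma'):=W(\Gamma'\backslash\HH^n)$.

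The spaces $W(S)$ are preserved by pulling back to finite covers. If $\dim S\geq3$, they are also preserved by restricting to a wall. Indeed, distinct walls meet transversally, and the class of a wall vanishes on that wall.

\section{A Lefschetz Theorem for Walls}\label{sec:lefschetz}

In this section, $F$ is a prime field and $b_l(\cdot):=b_l(\cdot\,;F)$.

\begin{lemma}\label{lem:span}
Let $H\leq A$ and let $\sigma_1,\dots,\sigma_e:H\to\Z$ be linearly independent homomorphisms. If $b_l(\ker\sigma_k)=0$ for every $k$, then $b_l(\ker\varphi)=0$ for every nonzero $\varphi$ in their $\Q$-span.
\end{lemma}
\begin{proof}
We may assume $e\geq2$. After passing to a subgroup of finite index and rescaling, $(\sigma_1,\dots,\sigma_e)$ maps $H$ onto $\Z^e$. Let $N$ be its kernel. Then $V:=D(N)H$ is a twisted Laurent polynomial ring in $x_1,\dots,x_e$ over $D(N)$. Put $U:=H_l(H;V)$. For $B\leq\Z^e$, let $H_B\leq H$ be its preimage and let $V_B:=D(N)H_B$. By (D1), (D2) and the flatness of Ore localization,
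\[
H_l(H_B;D(H_B))=D(H_B)\otimes_{V_B}U .
\]
So $b_l(H_B)=0$ if and only if $U$ is a torsion $V_B$-module.

Fix $u\in U$. For each $k$, the hypothesis gives a nonzero polynomial $f_k$ that does not involve $x_k$ and satisfies $f_ku=0$. Let $\mu_k$ be its largest monomial in the degree-lexicographic order. If $\mu_k$ divides a monomial $x^\alpha$, then $x^\alpha u$ is a left $D(N)$-combination of the elements $x^{\alpha'}u$ with $x^{\alpha'}$ smaller.

A monomial that is divisible by no $\mu_k$ has at least two exponents below $\max_k\deg\mu_k$. Hence the elements $x^\alpha u$, $\alpha\in[0,2\rho]^e$, span a space of dimension $O(\rho^{e-2})$. Multiplying by a monomial gives the same bound for $\alpha\in[-\rho,\rho]^e$. On the other hand, the image $B$ of $\ker\varphi$ in $\Z^e$ has on the order of $\rho^{e-1}$ points in this box. So a nonzero element of $V_B$ kills $u$.
\end{proof}

\begin{proposition}[Lefschetz Theorem]\label{prop:lefschetz}
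Let $S$ be a rational manifold and let $K\leq\pi_1S$ be the common kernel of $i\geq0$ classes $\varphi_1,\dots,\varphi_i\in W(S)$. Then $b_l(K)=0$ whenever $2l+i<\dim S$.
\end{proposition}
\begin{proof}
We use induction on $i$, for all $S$ at once. The case $i=0$ is Theorem~\ref{thm:singer}. Let $i\geq1$ and let $H$ be the common kernel of $\varphi_1,\dots,\varphi_{i-1}$. Then $b_l(H)=0$, so we may assume that $\varphi_i|_H\neq0$. By Lemma~\ref{lem:span}, it is enough to prove $b_l(N)=0$ for $N:=H\cap\ker\sigma$, where $\sigma$ is the class of a wall $\Sigma$ and $\sigma|_H\neq0$.

Put $V:=D(N)H$. The group $H$ acts without inversions on the tree dual to the lifts of $\Sigma$. Every vertex or edge stabilizer $J$ lies in $N$. Hence
\[
H_k(J;V)=V\otimes_{D(J)}H_k(J;D(J))
\]
is a free left $V$-module of rank $b_k(J)$.

The edge stabilizers are conjugate in $\pi_1S$ to $H\cap\pi_1\Sigma$. This is the common kernel of $i-1$ classes in $W(\Sigma)$, and $2l+(i-1)<\dim\Sigma$. By induction, their homology vanishes in degrees $l$ and $l-1$. The Mayer--Vietoris sequence of the tree now shows that $H_l(H;V)$ is the direct sum of the vertex terms, so it is free over $V$. Its localization $H_l(H;D(H))$ is zero. Therefore $H_l(N;D(N))=H_l(H;V)=0$.
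\end{proof}

\section{Fibering Along Walls}\label{sec:fiber}

\subsection{A Tower Defined by Hyperplanes}

A hyperplane in a cover of the Salvetti complex is a parallelism class of edges. Its edges carry a common generator, which orients them. Counting these edges with signs gives a \textbf{hyperplane class}, a homomorphism from the fundamental group of the cover to $\Z$.

Put $A_0:=A$. Given $A_r$, let $N_r$ be the common kernel of its hyperplane classes, and let $A_{r+1}$ be the subgroup on which all of them are even. These subgroups are normal in $A$, and $A_r$ has finite index. Also, $A_r/N_r$ is free abelian of finite rank, and $N_{r+1}\leq N_r\leq A_{r+1}$. By the choice of the embedding $\Gamma\leq A$, hyperplane classes restrict to combinations of wall classes. Thus,
\begin{equation}\label{eq:wall}
\text{every homomorphism $A_r/N_r\to\Q$ restricts to an element of $W(\Gamma\cap A_r)$.}
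\end{equation}

\begin{lemma}\label{lem:tower}
One has $\bigcap_rA_r=1$.
\end{lemma}
\begin{proof}
For a set $U$ of generators, let $A(U)$ be the subgroup it generates. We show by induction on $r$ that, if $w\notin A(U)$ has length at most $r$, then $w\notin A_rA(U)$. The lemma is the case $U=\emptyset$. There is nothing to prove for $r=0$.

Let $w\notin A(U)$ be a geodesic word of length at most $r+1$, and suppose that $wu\in A_{r+1}$ with $u\in A(U)$. Some generator $t\notin U$ occurs in $w$. Let $U'$ be the set of the other generators that commute with $t$. Two occurrences of $t$ bound a subword $tvt$, $t^{-1}vt^{-1}$, or $t^{\pm1}vt^{\mp1}$. Their edges lie in the same hyperplane of the cover for $A_r$ only if, respectively, $tv$, $vt^{-1}$, or $v$ lies in $A_rA(U')$. This element has length at most $r$, and it is not in $A(U')$ because $w$ is geodesic. By induction, the two hyperplanes are different. So the loop $wu$ crosses some hyperplane exactly once, which contradicts $wu\in A_{r+1}$.
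\end{proof}

\subsection{Fibering over a Field}

Fix injective homomorphisms $\chi_i:A_i/N_i\to\R$. Choose functions $c_i:A\to\R$ with $c_i(1)=0$ and $c_i(ag)=\chi_i(a)+c_i(g)$ for $a\in A_i$. Given $r$ and $\tau>0$, put
\[
c^\tau:=c_0+\tau c_1+\dots+\tau^rc_r .
\]
Its restriction to $A_r$ is a homomorphism. The kernel is $N_r$ for all but countably many $\tau$, and only such $\tau$ will be considered.

Consider the series $\sum d_gg$ over the cosets of $N_r$ in $A_r$, with $d_g\in D(N_r)$, that have finitely many terms below each value of $c^\tau$. They form a division ring. It contains $D(N_r)A_r$, and hence $D(A_r)$. Since $D(A)=D(A_r)A$, every element of $D(A)$ has an \textbf{expansion} as a series of the same kind over the cosets of $N_r$ in $A$. Let $\widehat{FA}$ be the space of those series whose coefficients lie in $FN_r$. We regard them as series in the elements of $A$ with coefficients in $F$.

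Fix $H\leq A$. Call $z\in D(H)$ \textbf{$(r,\tau)$-tame} if, for every $\gamma\in A$, the expansion of $\gamma z$ lies in $\widehat{FA}$ and is supported in $\gamma H$. Right multiplication by such a $z$ is an $A_r$-equivariant operator on $\widehat{FA}$ that lowers $c^\tau$ by at most a constant. In other words, it is a finite matrix over the Novikov ring of $FA_r$. The $(r,\tau)$-tame elements form a subring containing $FH$. Call $z$ \textbf{tame} if, for every large $r$, it is $(r,\tau)$-tame for all sufficiently small $\tau$.

\begin{lemma}\label{lem:tame}
Every element of $D(H)$ is tame.
\end{lemma}
\begin{proof}
It is enough to show that the inverse of a nonzero tame element is tame.

\medskip\noindent\textbf{Leading terms.}
Put $\bs c_r:=(c_0,\dots,c_r)$ and order $\R^{r+1}$ lexicographically. Since $N_i\leq A_{i+1}$, one has $\bs c_r(g)=\bs c_r(g')$ if and only if $N_rg=N_rg'$. For a nonzero finite sum $z=\sum d_gg\in D(N_r)A$, let $\nu_r(z)$ be the least value of $\bs c_r$ on its terms, and let $\ell_r(z)$ be the corresponding term. If $0\neq y\in D(N_r)A_r$, then $\ell_r(yz)=\ell_r(y)\ell_r(z)$. By (D2), every nonzero element of $D(A)$ has the form $y^{-1}z$. So we may extend the definitions by
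\[
\ell_r(y^{-1}z):=\ell_r(y)^{-1}\ell_r(z),\qquad \nu_r(y^{-1}z):=\nu_r(z)-\nu_r(y).
\]
Every nonzero $z\in D(A)$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item One has $\ell_r(az)=a\ell_r(z)$ for $a\in A_r$. For small $\tau$, the unique term of least $c^\tau$ in the expansion of $z$ is $\ell_r(z)$.
\item For $i\leq r$, $\nu_i(z)$ consists of the first $i+1$ coordinates of $\nu_r(z)$, and $\ell_r(z)=\ell_r(\ell_i(z))$.
\item If $a\in A\setminus A_r$, then $\ell_r(az)$ and $\ell_r(z)$ lie over different cosets of $A_r$.
\end{enumerate}
Property (a) and the first part of (b) are clear for finite sums, and they pass to fractions. The second part of (b) follows, since $\nu_i(z-\ell_i(z))>\nu_i(z)$ implies the same inequality for $\nu_r$. For (c), choose $i<r$ with $a\in A_i\setminus A_{i+1}$. Suppose that $\ell_r(z)\in D(N_r)g$ and $\ell_r(az)\in D(N_r)g'$. Then $\bs c_i(g')=\nu_i(az)=\bs c_i(ag)$. So $g'g^{-1}$ lies in $N_ia$, which is disjoint from $A_{i+1}$.

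\medskip\noindent\textbf{Inverting.}
Let $z\neq0$ be tame, at all levels $r\geq r_0$. By (a), the elements $\ell_{r_0}(\gamma z)$, $\gamma\in A$, lie in $FA$, and there are finitely many of them up to left translation. By Lemma~\ref{lem:tower}, for all large $r$, each of their supports injects into $A/N_r$. By (b), each $\ell_r(\gamma z)$ is then a scalar multiple of an element of $\gamma H$.

By (a) and (c), the $A_r$-equivariant operator $U:\gamma\mapsto\ell_r(\gamma z)$ is a permutation of $A$ up to nonzero scalars. For small $\tau$, right multiplication by $z$ equals $(1-Y)U$, where $Y$ raises $c^\tau$ by at least a positive constant. Its inverse is $U^{-1}\sum_{k\geq0}Y^k$. This series converges over the Novikov ring and preserves every coset $\gamma H$. Hence $z^{-1}$ is $(r,\tau)$-tame.
\end{proof}

\begin{proposition}\label{prop:fiber}
Let $H\leq A$ and let $C$ be a complex over $FH$, finitely generated in degrees $\leq j$. Assume that $D(H)\otimes C$ is exact in degrees $\leq j$. Then there are $r$ and $\psi:A_r/N_r\to\Z$ such that $C$, as a complex over $H\cap A_r$, is $(\pm\psi,j)$-contractible.
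\end{proposition}
\begin{proof}
There is a homotopy $h$ over $D(H)$ with $[\partial,h]=1$ in degrees $\leq j$. It has finitely many nonzero matrix entries. Choose $r$ and $\tau$ for which all of them are $(r,\tau)$-tame. Use $c^\tau$ as the height on each orbit of cells. Expand $h$, and keep only the terms that raise the height by at most $\rho$. This gives a map $h_\rho$ on $C$ that is equivariant under $H\cap A_r$, and $1-[\partial,h_\rho]$ raises the height by at least $\rho-O(1)$.

Lemma~\ref{lem:tame} applies equally to the functions $-c_i$, so one pair $(r,\tau)$ works for both signs. By openness, we may replace $c^\tau|_{A_r}$ with a nearby rational homomorphism on $A_r/N_r$, and then rescale it.
\end{proof}

\subsection{Fibering over the Integers}

This subsection is needed only for even $n$. Fix a prime $p$ and let
\[
\mathcal O:=\varprojlim_k\,(\Z/p^k)((A)).
\]
This ring has no $p$-torsion, and its elements that are nonzero modulo $p$ are units. So $\mathcal O[1/p]$ is a division ring. Let $E(H)$ be the division subring generated by $\Z H$, and put $O(H):=E(H)\cap\mathcal O$. The elements of $E(H)$ are supported in $H$. Hence (D1) and (D2) hold for $E$, and by~\cite{Hu}, $E(H)$ computes $b_l(H;\Q)$. The ring $O(H)$ is a noncommutative discrete valuation ring with uniformizer $p$. Its residue ring $\bar E(H)$ is a division subring of $\F_p((A))$ that contains $\F_pH$ and is supported in $H$.

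By comparing supports, $O(A)=O(A_r)A$. After scaling by a power of $p$, every element of $O(A_r)$ is a fraction $y^{-1}z$ with $y,z\in O(N_r)A_r$ and $y$ nonzero modulo $p$. Such a $y$ is invertible among the series with coefficients in $O(N_r)/p^k$. So expansions and tameness make sense modulo $p^k$, with $(\Z/p^k)N_r$ in place of $FN_r$.

\begin{lemma}\label{lem:padic}
Every element of $O(H)$ is tame modulo $p^k$, for every $k$.
\end{lemma}
\begin{proof}
The elements that are tame modulo all powers of $p$ form a subring $T\supseteq\Z H$. If $z\in O(H)$ and $pz\in T$, then $z\in T$. Let $z\in T$ be nonzero modulo $p$. The inversion argument in Lemma~\ref{lem:tame} used only the independence of cosets and the existence of fractions. Both hold for $\bar E$, so $z^{-1}$ is tame modulo $p$. A Novikov matrix modulo $p^k$ that is invertible modulo $p$ is invertible, and the inverse still preserves the cosets $\gamma H$. Hence $z^{-1}\in T$. It follows that $T[1/p]$ is a division ring, and so $T=O(H)$.
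\end{proof}

\begin{proposition}\label{prop:integral}
If $2j+1<n$, then some subgroup $\Gamma'\leq\Gamma$ of finite index has a nonzero class $\varphi\in W(\Gamma')$ whose kernel has type $\FP_j(\Z)$.
\end{proposition}
\begin{proof}
Let $C$ be a finite resolution over $\Z\Gamma$. Say that an integral class $\varphi\in W(\Gamma')$ is \emph{good over $R$} if $R\otimes C$ is $(\pm\varphi,j)$-contractible over $\Gamma'$. By Theorem~\ref{thm:singer}, Proposition~\ref{prop:fiber} and~\eqref{eq:wall}, some class is good over $\Q$, and hence over $\Z$ with finitely many primes inverted. We remove these primes one at a time, and then~\eqref{eq:BR} completes the proof. So let $\varphi\in W(\Gamma')$ be good over $R[1/p]$, where $R\subseteq\Q$. We will find a class that is good over $R$.

\medskip\noindent\textbf{A contraction of bounded width.}
Let $K:=\ker\varphi$. The ring $V:=O(K)\Gamma'$ is a twisted Laurent polynomial ring in one variable over $O(K)$, so it is Noetherian. Let $l\leq j$. Proposition~\ref{prop:lefschetz} gives $b_l(K;\Q)=b_l(K;\F_p)=0$. The first equality shows that $p$ acts nilpotently on the finitely generated module $H_l(\Gamma';V)$. The second gives $H_l(\Gamma';V/p)=0$, so $p$ acts surjectively. Thus $H_l(\Gamma';V)=0$, and there is a homotopy $h$ over $V$ with $[\partial,h]=1$ in degrees $\leq j$. Choose $w$ such that each of $h$ and $\partial$ changes the $\varphi$-height by at most $w$.

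\medskip\noindent\textbf{Clearing denominators.}
Since $\varphi$ is good over $R[1/p]$, there are $k$ and a homotopy $h'$ over $R$ such that
\[
e:=p^k-[\partial,h']
\]
raises the $\varphi$-height by at least $2w+1$ in degrees $\leq j$.

Apply Lemma~\ref{lem:padic}, with $H=K$ and this $k$, to the coefficients of the entries of $h$. Let $\psi$ be the resulting homomorphism $c^\tau$ on $\Gamma'\cap A_r$. Truncate the expansion of $h$ modulo $p^k$ at $\rho$, as in Proposition~\ref{prop:fiber}, and lift it to an integral map $h_\rho$ with the same support. In degrees $\leq j$, we obtain
\[
f:=1-[\partial,h_\rho]=s+p^kg .
\]
Here $s$ raises the $\psi$-height by at least $\rho-O(1)$, and $g$ lowers it by at most $O(1)$. Both maps change the $\varphi$-height by at most $2w$, by the support condition in the definition of tameness. The constants do not depend on $\rho$.

\medskip\noindent\textbf{Combining the two heights.}
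By~\eqref{eq:bezout}, the identity is homotopic over $R$ to
\[
s+eg+h'(s\partial-\partial s)/p^k .
\]
The middle term raises the $\varphi$-height by at least $1$ and lowers the $\psi$-height by at most $O(1)$. The other two terms raise the $\psi$-height by $\rho-O(1)$ and lower the $\varphi$-height by at most $O(1)$. Choose $\eta>0$ small, and then $\rho$ large. Then all three terms raise the height for $\varphi+\eta\psi$.

The same argument applies to $-\varphi$ and $-c_i$, and $k,r,\tau,\eta$ can be chosen to suit both signs. By~\eqref{eq:wall} and openness, $\varphi+\eta\psi$ can be replaced by an integral class in $W(\Gamma'\cap A_r)$.
\end{proof}

\section{Sparse Homotopies}\label{sec:sparse}

Consider complexes over $RH$. A map, or a set of cells, is \textbf{periodic} if it is equivariant, or invariant, under some subgroup $H'$ of finite index. The \textbf{density} of a periodic set is the number of its $H'$-orbits divided by $[H:H']$. A map is \textbf{$\epsilon$-sparse} if its image lies in the span of a periodic set of density at most $\epsilon$. If $s$ is $\epsilon$-sparse, then so is $sf$ for every $f$. If $f$ is periodic on a finitely generated module, then $fs$ is $O_f(\epsilon)$-sparse.

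\begin{definition}
Let $C$ be a complex that is finitely generated in degrees $\leq j$.
\begin{enumerate}[label=(\roman*)]
\item $C$ is \textbf{$j$-sparse} if, for every $\delta>0$, there is a periodic $h$ such that $1-[\partial,h]$ is $\delta$-sparse in degrees $\leq j$. This holds vacuously for $j=-1$.
\item $C$ is \textbf{steadily $j$-sparse} if, for every $\epsilon>0$, there is a periodic $h_0$ with the following property: for every $\delta>0$, the homotopy $h$ in (i) can be chosen so that $h-h_0:C_j\to C_{j+1}$ is $\epsilon$-sparse.
\end{enumerate}
\end{definition}

Both properties are unaffected by restricting to a subgroup of finite index. They also transfer between resolutions. Let $C$ be a resolution and let $C'$ be a resolution or a $j$-truncation, both finitely generated in degrees $\leq j$. In these degrees, there are equivariant chain maps $\alpha:C\to C'$ and $\beta:C'\to C$ with $\beta\alpha=1-[\partial,g]$, and $\beta$ extends to degree $j+1$. Then
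\[
\beta(1-[\partial,h])\alpha=1-[\partial,g+\beta h\alpha].
\]
So $C$ is $j$-sparse if $C'$ is. If $C'$ is finite and steadily $j$-sparse, then $C$ is steadily $j$-sparse.

\begin{lemma}\label{lem:spare}
A finite $(j+1)$-sparse complex is steadily $j$-sparse.
\end{lemma}
\begin{proof}
If $s_0=1-[\partial,h_0]$ and $s_1=1-[\partial,h_1]$, then
\begin{equation}\label{eq:product}
s_0s_1=1-[\partial,h_0+s_0h_1].
\end{equation}
Take $s_0$ to be $\epsilon$-sparse in degrees $\leq j+1$, and then take $s_1$ as sparse as needed.
\end{proof}

\begin{lemma}\label{lem:fields}
Let $C$ be a finite complex over $\Z H$. If $F\otimes C$ is $j$-sparse for every prime field $F$, then $C$ is $j$-sparse.
\end{lemma}
\begin{proof}
All identities below are in degrees $\leq j$. Clearing denominators over $\Q$ gives an integer $a\geq1$ and a periodic integral $h$ such that $e:=a-[\partial,h]$ is $\delta$-sparse.

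We claim that some chain map $f$, periodically homotopic to the identity, has the form $f=s+ag$ with $s$ as sparse as we like. For $a=1$ this is trivial. For a prime $a$, lift a homotopy from $\F_a$. If $f=s+ag$ and $f'=s'+a'g'$, then
\[
ff'=(sf'+ags')+aa'gg',
\]
and the first summand is sparse when $s'$ is chosen after $g$. This proves the claim.

Now choose $s$ after $h$. The right-hand side of~\eqref{eq:bezout} is then $2\delta$-sparse.
\end{proof}

\begin{lemma}[Mapping Tori]\label{lem:torus}
Let $H=K\rtimes\langle t\rangle$, where $t$ has infinite order, and let $P$ be a $j$-truncation over $RK$. There is a $j$-truncation $C$ over $RH$ such that:
\begin{enumerate}[label=(\roman*)]
\item If $P$ is $(j-1)$-sparse, then $C$ is $j$-sparse.
\item If $j\geq1$ and $P$ is $j$-sparse, then $C$ is steadily $j$-sparse.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $RH\otimes_{RK}P=\bigoplus_{i\in\Z}t^i\otimes P$, and call $t^i\otimes P$ \emph{level $i$}. In degrees $\leq j$, choose an $H$-equivariant augmentation-preserving chain map $T$ that takes each level to the next. For each cell $x$ of degree at most $j$, add a cylinder cell $\overline x$ with
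\[
\partial\overline x=x-Tx-\overline{\partial x}.
\]
The result $C$ is a $j$-truncation of the usual mapping torus resolution.

\medskip\noindent\textbf{Pushing to every $L$-th level.}
Fix $L$, and let $Q$ be the sum of the levels divisible by $L$. Its cells have density $O(1/L)$. For $x\in Q$, put
\[
Jx:=\sum_{0\leq i<L}\overline{T^ix},\qquad\text{so that}\qquad \partial Jx=x-T^Lx-J\partial x .
\]
If $x$ lies $d\in\{0,\dots,L-1\}$ levels below a level of $Q$, put $G_0x:=\sum_{0\leq i<d}\overline{T^ix}$ and $G_0\overline x:=0$. The map $\pi:=1-[\partial,G_0]$ sends $x$ to $T^dx$. It sends $\overline x$ to $Jx$ if $d=0$, and to $0$ otherwise. So, in degrees $\leq j$, it takes values in $Q\oplus JQ$.

\medskip\noindent\textbf{Thinning the cylinders.}
Let $k$ and $k^\flat$ be periodic homotopies of $P$, and put $s:=1-[\partial,k]$ and $s^\flat:=1-[\partial,k^\flat]$. Extend them to $Q$ by $t^L$-equivariance. The extensions are periodic. Indeed, for $j\geq1$ the group $K$ is finitely generated, so each subgroup of finite index contains a characteristic one. For $j=0$ we only use $k=k^\flat=0$. On $Q\oplus JQ$, define
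\[
G_1x:=kx,\qquad G_1Jx:=-Jk^\flat x-kT^Lk^\flat x,
\]
and let $f:=1-[\partial,G_1]$. Substituting $\partial k=1-s-k\partial$ gives, in degrees $\leq j$,
\begin{equation}\label{eq:f}
fx=sx,\qquad fJx=Js^\flat x+(k^\flat-k)x-sT^Lk^\flat x+kT^Ls^\flat x .
\end{equation}
Also, $f\pi=1-[\partial,h]$ with $h:=G_0+G_1\pi$.

For (i), take $k^\flat=k$. The image of $f\pi$ in degrees $\leq j$ lies in $Q+Js(Q_{\leq j-1})$. Choose $L$ large, and then $s$ sufficiently sparse.

For (ii), let $\epsilon>0$. Choose $L$, and then $s_0=1-[\partial,k_0]$ sparse in degrees $\leq j$, so that $Q+Js_0(Q_j)$ is supported on a set of density at most $\epsilon$. Given $\delta$, choose $s_1=1-[\partial,k_1]$ and then $s_2=1-[\partial,k_2]$. Following~\eqref{eq:product}, put
\[
s:=s_0s_1,\quad k:=k_0+s_0k_1,\qquad s^\flat:=ss_2,\quad k^\flat:=k+sk_2 .
\]
The choice of $s_1$ makes $s$ as sparse as we like, and with it $k^\flat-k=sk_2$ on $Q_{\leq j-1}$. The choice of $s_2$ then does the same for $Js^\flat$ and $kT^Ls^\flat$. By~\eqref{eq:f}, we can make $f\pi$ $\delta$-sparse in degrees $\leq j$.

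Finally, let $G_2$ vanish on $Q$ and send $Jx$ to $-Jk_0x$. The map $h_0:=G_0+G_2\pi$ does not depend on $\delta$. Since $k^\flat-k_0=s_0(k_1+s_1k_2)$, the image of $h-h_0$ on $C_j$ lies in $Q+Js_0(Q_j)$.
\end{proof}

\begin{proposition}\label{prop:sparse}
Let $F$ be a prime field, let $\Gamma'\leq\Gamma$ have finite index, and let $K$ be the common kernel of $i\geq0$ classes in $W(\Gamma')$. If $2j+i<n$, then every resolution over $FK$ that is finitely generated in degrees $\leq j$ is $j$-sparse.
\end{proposition}
\begin{proof}
We use induction on $j$, starting from the vacuous case $j=-1$. By Proposition~\ref{prop:lefschetz}, $b_l(K;F)=0$ for $l\leq j$. Proposition~\ref{prop:fiber} and~\eqref{eq:BR} give $r$ and $\psi$ such that $K\cap A_r=K'\rtimes\Z$, where $K':=K\cap\ker\psi$ has type $\FP_j(F)$. By~\eqref{eq:wall}, $K'$ is the common kernel of $i+1$ classes in $W(\Gamma'\cap A_r)$. Since $2(j-1)+(i+1)<n$, its $j$-truncations are $(j-1)$-sparse by induction. Apply Lemma~\ref{lem:torus}(i).
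\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Take $\Gamma$ of finite index in $\pi_1M$, and let $j$ be the largest integer below $n/2$. By Proposition~\ref{prop:sparse} with $i=0$ and Lemma~\ref{lem:fields}, the integral simplicial chain complex of the universal cover is $j$-sparse. Let $s=1-[\partial,h]$ be $\delta$-sparse in degrees $\leq j$. Let $M'$ be a finite cover to which $h$ and the sparse set both descend, and let $Y$ be the subcomplex generated by this set. Then $Y$ has $O(\delta\deg(M'\to M))$ simplices. Every cycle $z$ of degree at most $j$, with any local coefficients, is homologous to the cycle $sz$ in $Y$.
\end{proof}

\begin{proposition}\label{prop:steady}
Let $n\geq4$ and $j:=\lfloor n/2\rfloor-1$. Every finite resolution over $\Z\Gamma$ is steadily $j$-sparse.
\end{proposition}
\begin{proof}
If $n$ is odd, then $2(j+1)<n$. The claim follows from Proposition~\ref{prop:sparse} and Lemmas~\ref{lem:fields} and~\ref{lem:spare}.

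Let $n$ be even, so that $2j+1=n-1$. Proposition~\ref{prop:integral} gives $\Gamma'=K\rtimes\Z$, where $K$ has type $\FP_j(\Z)$ and is the kernel of a class in $W(\Gamma')$. Let $P^\infty$ be a resolution over $\Z K$ that is finitely generated in degrees $\leq j$. By Lemmas~\ref{lem:fields} and~\ref{lem:torus}(ii), it is enough to find one $j$-truncation $P\subseteq P^\infty$ that is $j$-sparse over every prime field.

\medskip\noindent\textbf{Choosing the truncation.}
By Proposition~\ref{prop:lefschetz}, $b_l(K;F)=0$ for all $l\leq j$ and all prime fields $F$. So, for each $F$, every sufficiently large truncation satisfies the hypothesis of Proposition~\ref{prop:fiber}. First choose a truncation that does so for $\Q$. The homotopies given by that proposition have finitely many denominators, so they also work modulo all but finitely many primes. Then enlarge the truncation to suit the remaining primes. We obtain $P$ such that, for each $F$, the complex $F\otimes P$ is $(\pm\psi,j)$-contractible for some nonzero integral $\psi$ on a subgroup of finite index in $K$. Fix $F$ and work over it.

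\medskip\noindent\textbf{Moving cycles to a band.}
Let $u_\pm=1-[\partial,h_\pm]$ raise, respectively lower, the $\psi$-height. For a $j$-cycle $z$ of $P$, the locally finite chains $w_\pm:=\sum_{i\geq0}h_\pm u_\pm^iz$ satisfy $\partial w_\pm=z$. Let $\theta$ be the projection onto the cells of nonnegative height. The chain $w:=(1-\theta)w_++\theta w_-$ is finite, and
\[
z-\partial w=\partial\theta(w_+-w_-).
\]
Since $w_+-w_-$ is a cycle, the right-hand side is supported in a band of heights $[-b,b]$, where $b$ does not depend on $z$. Let $B$ be the set of $j$-cells with height in $[-b,b]+L\Z$. It is periodic and has density $O(1/L)$.

\medskip\noindent\textbf{Correcting the homotopy.}
By Proposition~\ref{prop:sparse} with $i=1$, there is a periodic homotopy $h$ of $P^\infty$ such that $1-[\partial,h]$ is $\delta$-sparse in degrees $\leq j$. Below degree $j$, it takes values in $P$. For each $j$-cell $x$, the previous step gives $h'x\in P_{j+1}$ such that $\partial hx-\partial h'x$ is supported in $B$. This choice can be made periodically. Replacing $h$ by $h'$ in degree $j$ gives a homotopy of $P$ for which $1-[\partial,h]$ is $(\delta+O(1/L))$-sparse in degrees $\leq j$.
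\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to treat the lattice $\Gamma$ fixed in Subsection~\ref{subsec:walls}. Put $j:=\lfloor n/2\rfloor-1$ and $d:=n-j-1=\lceil n/2\rceil$. Note that $d\geq3$. Let $X$ be a smooth $\Gamma$-invariant triangulation of $\HH^n$, and let $C$ be the integral chain complex of the dual cell decomposition. By Proposition~\ref{prop:steady}, $C$ is steadily $j$-sparse.

\medskip\noindent\textbf{A convergent sequence of homotopies.}
For each $r\geq1$, let $h_0^{(r)}$ be the map given by steady sparseness for $\epsilon=2^{-r}$. Then choose $h^{(r)}$, with $h^{(r)}-h_0^{(r)}$ being $2^{-r}$-sparse on $C_j$, such that both $s^{(r)}:=1-[\partial,h^{(r)}]$ and $h_0^{(r+1)}s^{(r)}$ are $2^{-r}$-sparse on $C_j$. Define
\[
S_r:=s^{(r)}\cdots s^{(1)},\qquad G_1:=h^{(1)},\qquad G_{r+1}:=G_r+h^{(r+1)}S_r .
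\]
Then $S_r=1-[\partial,G_r]$. The map $G_{r+1}-G_r$ is $2^{1-r}$-sparse on $C_j$, and the map $\partial-\partial G_r\partial=S_r\partial$ is $2^{-r}$-sparse on $C_{j+1}$.

\medskip\noindent\textbf{Duality.}
The $i$-cells of $C$ correspond to the $(n-i)$-simplices of $X$. Under this correspondence, the transpose of $\partial:C_{j+1}\to C_j$ is, up to sign, $\partial:C_{d+1}(X)\to C_d(X)$. Periodic maps have finite rows and columns, so they can be transposed. Let $g_r:C_d(X)\to C_{d+1}(X)$ be the transpose of $G_r$, with the same sign. The transpose of a sparse map vanishes outside a sparse set. Therefore:
\begin{itemize}
\item $g_{r+1}\sigma=g_r\sigma$ for all $d$-simplices $\sigma$ outside a periodic set of density at most $2^{1-r}$;
\item $\partial g_r\partial\sigma=\partial\sigma$ for all $(d+1)$-simplices $\sigma$ outside a periodic set of density at most $2^{-r}$.
\end{itemize}

\noindent\textbf{An exact random splitting.}
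Let $\omega$ be a Haar-random element of the profinite completion of $\Gamma$, on which $\Gamma$ acts freely. Periodic maps and sets can be translated by $\omega$, by using any sufficiently close element of $\Gamma$. A given simplex belongs to the translate of a periodic set with probability at most the density of that set. By the Borel--Cantelli lemma, the translates of $g_r$ almost surely stabilize on every simplex. Their limit $\bs g_\omega:C_d(X)\to C_{d+1}(X)$ is measurable and equivariant in $\omega$, and it satisfies $\partial\bs g_\omega\partial=\partial$.

Write $Z_i$ for the group of $i$-cycles of $X$. Since $X$ is contractible, $\bs p:=\partial\bs g_\omega$ is a projection of $C_d(X)$ onto $Z_d$. Also, $\partial$ maps $(1-\bs p)C_d(X)$ isomorphically onto $Z_{d-1}$.

\medskip\noindent\textbf{Constructing the complex.}
We use the Eilenberg swindle. Start with the $(d-1)$-skeleton of $X$. For every $d$-simplex $\sigma$ and every $k\geq0$, attach a triangulated $(d-1)$-sphere at a vertex of $\sigma$, equivariantly. The resulting complex $X'$ is $(d-2)$-connected. Since $d\geq3$, the Hurewicz theorem gives
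\[
\pi_{d-1}(X')=H_{d-1}(X')=Z_{d-1}\oplus\bigoplus_{k\geq0}C_d(X).
\]
By the previous step, the map
\[
\bs\Theta:\bigoplus_{k\geq0}C_d(X)\to H_{d-1}(X'),\qquad
(x_k)_k\mapsto\Big(\partial x_0,\ \big(\bs px_k+(1-\bs p)x_{k+1}\big)_k\Big),
\]
is an isomorphism.

For each basis element $(\sigma,k)$, represent $\bs\Theta(\sigma,k)$ by a simplicial map from a triangulated $(d-1)$-sphere to $X'$, and attach a simplicial mapping cone of this map. There are countably many possible choices and $\Gamma$ acts freely on the simplices, so the choices can be made measurably and equivariantly. Up to homotopy, we have attached $d$-cells along a basis of $H_{d-1}(X')$. The result is a simply connected acyclic invariant complex of dimension $d$. It is therefore contractible, and the ergodic dimension is at most $d$.

\medskip\noindent\textbf{The lower bound.}
If $n$ is even, then $\beta_{n/2}(\Gamma)>0$ by~\cite{Do}, so the ergodic dimension is at least $n/2$. Let $n=2m+1$. Then $\beta_m(\Gamma)=0$, whereas the stabilizer $H\leq\Gamma$ of a rational hyperplane is the fundamental group of a closed hyperbolic $2m$-manifold and has $\beta_m(H)>0$. By Lemma~\ref{lem:subgroup}, the ergodic dimension of $\Gamma$ is larger than $m$.
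\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
Theorem~\ref{thm:main} and Lemma~\ref{lem:subgroup} bound the ergodic dimension of $H$ by $d=\lceil n/2\rceil$. Hence $\beta_k(H)=0$ for $k>d$. If $n$ is odd, then $\beta_d(\Gamma)=0$, and the same lemma gives $\beta_d(H)=0$.
\end{proof}

\begin{thebibliography}{CGMT}

\bibitem[ABFG]{ABFG} M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk and D.~Gaboriau. On homology torsion growth. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem[Ag]{Ag} I.~Agol. Criteria for virtual fibering. \emph{J. Topol.} 1, 2008.

\bibitem[AOS]{AOS} G.~Avramidi, B.~Okun and K.~Schreve. Homology growth, hyperbolization, and fibering. \emph{Geom. Funct. Anal.} 34, 2024.

\bibitem[BHW]{BHW} N.~Bergeron, F.~Haglund and D.~T.~Wise. Hyperplane sections in arithmetic hyperbolic manifolds. \emph{J. Lond. Math. Soc.} 83, 2011.

\bibitem[BR]{BR} R.~Bieri and B.~Renz. Valuations on free resolutions and higher geometric invariants of groups. \emph{Comment. Math. Helv.} 63, 1988.

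\bibitem[BG]{BG} C.~J.~B.~Brookes and J.~R.~J.~Groves. Modules over crossed products of a division ring by an abelian group I. \emph{J. Algebra} 229, 2000.

\bibitem[Ch]{Ch} J.~G.~Chen. On a twisted Singer conjecture. arXiv:2607.25615, 2026.

\bibitem[CGMT]{CGMT} C.~T.~Conley, D.~Gaboriau, A.~S.~Marks and R.~D.~Tucker-Drob. One-ended spanning subforests and treeability of groups. arXiv:2104.07431, 2021.

\bibitem[Do]{Do} J.~Dodziuk. $L^2$ harmonic forms on rotationally symmetric Riemannian manifolds. \emph{Proc. Amer. Math. Soc.} 77, 1979.

\bibitem[Fi]{Fi} S.~P.~Fisher. Improved algebraic fibrings. \emph{Compos. Math.} 160, 2024.

\bibitem[Fr]{Fr} M.~Fr\k{a}czyk. Growth of mod-2 homology in higher-rank locally symmetric spaces. \emph{Duke Math. J.} 171, 2022.

\bibitem[Ga00]{Ga00} D.~Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.} 139, 2000.

\bibitem[Ga02]{Ga02} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 95, 2002.

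\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise. Special cube complexes. \emph{Geom. Funct. Anal.} 17, 2008.

\bibitem[HW12]{HW12} F.~Haglund and D.~T.~Wise. A combination theorem for special cube complexes. \emph{Ann. of Math.} 176, 2012.

\bibitem[Hu]{Hu} I.~Hughes. Division rings of fractions for group rings. \emph{Comm. Pure Appl. Math.} 23, 1970.

\bibitem[Kh]{Kh} A.~Khezeli. Products of infinite countable groups have fixed price one. arXiv:2509.08325, 2025.

\bibitem[Ki]{Ki} D.~Kielak. Residually finite rationally solvable groups and virtual fibring. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem[OS]{OS} B.~Okun and K.~Schreve. Orders and fibering. Preprint, 2024.

\bibitem[OA]{OA} OpenAI. A group without fixed price. Preprint, github.com/openai/math, 2026.

\bibitem[Si]{Si} \emph{The $\F_p$-Singer conjecture for hyperbolic manifolds}. arXiv:2612.35185, 2026.

\bibitem[Sl]{Sl} R.~Slutsky. A product-neighbourhood criterion for fixed price one. arXiv:2607.20273, 2026.

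\end{thebibliography}

\end{document}
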